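\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Hit}{\mathcal{H}}
\newcommand{\Fl}{\mathcal{F}}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title{Simple length rigidity for Hitchin representations in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
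We prove that a Hitchin representation of a closed surface of genus at least three into a split simple Lie group is determined, up to an automorphism of the Lie group, by the lengths of the non-separating simple closed curves. Length may be measured by any linear form on the Cartan subspace that does not vanish on all these curves. In genus two this statement fails as soon as the rank is at least two, and we prove that the hyperelliptic involution accounts for all the counterexamples.
\end{abstract}

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$, with fundamental group $\Gamma$. Let $G$ be the group of real points of a split adjoint simple algebraic group, for instance $\PGL_d(\R)$. A \emph{Hitchin representation} is a homomorphism $\rho:\Gamma\to G$ that can be deformed to the holonomy of a hyperbolic structure followed by a principal embedding $\PGL_2(\R)\to G$ (see \cite{Hit92}).

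Denote by $\lambda:G\to\fa$ the Jordan projection. For $\PGL_d(\R)$, it lists in decreasing order the logarithms of the moduli of the eigenvalues of a lift of determinant $\pm1$. Each linear form $\varphi$ on $\fa$ assigns a \emph{length} $\varphi(\lambda(\rho(\gamma)))$ to every oriented closed curve $\gamma$. Familiar examples are the logarithm of the spectral radius, the simple root lengths, and the \emph{Hilbert length}, which compares the largest eigenvalue with the smallest.

The lengths of all closed curves determine a Zariski-dense representation up to an automorphism of $G$. This follows from Benoist's theorem that the Jordan projections of a Zariski-dense subgroup of a semi-simple group span the Cartan subspace \cite{Ben97}; see \cite{DK00,BCLS15}. A hyperbolic structure, however, is already determined by the lengths of its \emph{simple} closed geodesics. The \emph{simple length rigidity} problem asks whether the same holds for Hitchin representations.

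Bridgeman, Canary and Labourie \cite{BCL20} proved that it does when $g\geq3$, $G=\PGL_d(\R)$ and length is measured by the spectral radius. They also treated the Hilbert length when $g\geq 3$ and $d=3$. To our knowledge, genus two, general length functions and general split groups have not been treated in the literature. In this paper we solve the problem in all these cases.

\subsection{Main results}

The \emph{dual} $\rho^*$ of $\rho$ is its composition with the Chevalley involution of $G$, which is the inverse transpose for $\PGL_d(\R)$. When $g=2$, we denote by $h$ an automorphism of $\Gamma$ induced by the hyperelliptic involution of $S$. We first consider the whole Jordan projection.

\begin{thm}\label{thm:jordan}
Let $\rho_1,\rho_2:\Gamma\to G$ be Hitchin representations. The following are equivalent:
\begin{enumerate}
\item $\lambda(\rho_1(\gamma))=\lambda(\rho_2(\gamma))$ for every oriented non-separating simple closed curve $\gamma$;
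\item $\rho_2$ is conjugate to $\rho_1$, or $g=2$ and $\rho_2$ is conjugate to $\rho_1^*\circ h$.
\end{enumerate}
\end{thm}

It turns out that one real number per curve carries the same information, up to the symmetries of the Dynkin diagram.

\begin{thm}\label{thm:main}
Let $\rho_1,\rho_2:\Gamma\to G$ be Hitchin representations and $\varphi_1,\varphi_2$ linear forms on $\fa$. Suppose that
\[\varphi_1(\lambda(\rho_1(\gamma)))=\varphi_2(\lambda(\rho_2(\gamma)))\]
for every oriented non-separating simple closed curve $\gamma$, and that these numbers are not all zero. Then there is $\tau\in\Aut(G)$ such that $\rho_2=\tau\circ\rho_1$, or $g=2$ and $\rho_2=\tau\circ\rho_1\circ h$.
\end{thm}

No positivity or rationality is required of the two linear forms. For the classical length functions we obtain the following.

\begin{cor}\label{cor:classical}
Let $\rho:\Gamma\to\PGL_d(\R)$ be a Hitchin representation. Up to conjugation, the Hitchin representations which have, on all non-separating simple closed curves,
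\begin{enumerate}
\item the same spectral radius as $\rho$ are $\rho$ and, if $g=2$, $\rho^*\circ h$;
\item the same Hilbert length as $\rho$ are $\rho$, $\rho^*$ and, if $g=2$, $\rho\circ h$ and $\rho^*\circ h$.
\end{enumerate}
\end{cor}

The case $g\geq3$ of the first item is the theorem of \cite{BCL20}. We also obtain a version, for simple curves, of Benoist's theorem \cite{Ben00} that the Jordan projections of a Zariski-dense group generate a dense subgroup of~$\fa$.

\begin{cor}\label{cor:dense}
Let $\rho:\Gamma\to\PGL_d(\R)$ be a Hitchin representation, with $d\geq3$. The Jordan projections of the non-separating simple closed curves generate a dense subgroup of $\fa$, unless $\rho$ is conjugate to $\rho^*$, or $g=2$ and $\rho$ is conjugate to $\rho\circ h$.
\end{cor}

The alternative in genus two cannot be dropped when $G\neq\PGL_2(\R)$, see Remark~\ref{rem:sharp}.

\subsection{Strategy of proof}

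As in the work of Bridgeman--Canary \cite{BC17} and in \cite{BCL20}, we extract information from the asymptotic expansion of eigenvalues under powers of a Dehn twist. The first order of this expansion shows that the simple Jordan projections of $(\rho_1,\rho_2)$ span a Cartan subspace of a subalgebra of $\fg\oplus\fg$ containing a principal $\mathfrak{sl}_2$. Dynkin's classification then reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:jordan}.

To prove the latter, we consider curves that run through several handles of $S$. With three handles, their lengths determine the cross-ratios between the endpoints of simple curves in two of the handles. We show that these cross-ratios determine the representation, by constructing curves tangent to the simple root directions inside the Zariski closure of the set of endpoints.

In genus two, only a sum of two cross-ratios is available. Its mixed derivative gives a sum $R_\alpha+R'_\alpha$ for each simple root $\alpha$. The product $R_\alpha R'_\alpha$ is also determined by simple lengths, so the two terms are known up to order. A second differentiation shows that the order can be chosen consistently along the Dynkin diagram. The identity behind this step, namely that the mixed derivative of the logarithm of a principal minor is a monomial in the principal minors, is the one that underlies the Leznov--Saveliev solution of the Toda system \cite{LS79}.

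\paragraph{Organisation of the paper} Section~\ref{sec:reminders} fixes notation and states the results that we quote. Section~\ref{sec:twist} contains three lemmas on Dehn twists. In Section~\ref{sec:span} we describe the span of the simple Jordan spectrum, and in Section~\ref{sec:handles} we study the cross-ratios between two handles. The theorems and their corollaries are proved in Section~\ref{sec:proofs}.

\section{Reminders and basic facts}\label{sec:reminders}

\subsection{Split groups and cross-ratios}

Let $T\subset G$ be a split maximal torus with Lie algebra $\fa$, and let $B^\pm=TN^\pm$ be opposite Borel subgroups. Denote by $\Delta$ the set of simple roots, by $(E_\alpha,\alpha^\vee,F_\alpha)$ the associated $\mathfrak{sl}_2$-triples, and by $\omega_\alpha$ the fundamental weights. Since $G$ is adjoint, $t\mapsto(t^\alpha)_{\alpha\in\Delta}$ is an isomorphism from $T$ to $(\R^*)^\Delta$.

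For $M=M_-M_0M_+\in N^-TN^+$, we use the following notation.
\begin{itemize}
\item $\delta(M)\in\fa$ is defined by $\alpha(\delta(M))=\log|M_0^\alpha|$ for all $\alpha\in\Delta$.
\item $p_\alpha(M)$ is the coefficient of $F_\alpha$ in $\log M_-$, and $q_\alpha(M)$ is the coefficient of $E_\alpha$ in $\log M_+$.
\end{itemize}
The group $G$ acts projectively on the module $V_\alpha$ of highest weight $\omega_\alpha$. We use matrices of determinant $\pm1$, in a weight basis which begins with a highest weight vector and its image under $F_\alpha$. Then $\omega_\alpha(\delta(M))=\log|M_{11}|$, and $\omega_\alpha(\lambda(M))$ is the logarithm of the spectral radius. Computing the upper left block of $M_-M_0M_+$ gives
\begin{equation}\label{eq:block}
\frac{M_{11}M_{22}-M_{12}M_{21}}{M_{11}^2}=\frac1{M_0^\alpha}.
\end{equation}

Let $\Fl$ be the variety of Borel subgroups, or \emph{flags}. If $x_j=M_j\cdot B^+$ and $y_j=K_j^{-1}\cdot B^-$ for $j=1,2$, with each $x_j$ transverse to each $y_k$, their \emph{cross-ratio} is
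\[[y_1,y_2;x_1,x_2]=\delta(K_1M_1)+\delta(K_2M_2)-\delta(K_1M_2)-\delta(K_2M_1)\in\fa.\]
It depends only on the four flags and is $G$-invariant. The Chevalley involution is $\theta(M)=(M^\top)^{-1}$, where $\top$ is the anti-automorphism that fixes $T$ and exchanges $E_\alpha$ with $F_\alpha$. We have $\lambda(\theta(M))=\lambda(M^{-1})$ and $\delta(M^\top)=\delta(M)$. The second identity yields
\begin{equation}\label{eq:dual}
[\theta x_1,\theta x_2;\theta y_1,\theta y_2]=[y_1,y_2;x_1,x_2].
\end{equation}

\begin{fact}[{\cite{Dyn52}, see also \cite{Sam24}}]\label{fact:dynkin}
Let $\fh$ be a proper subalgebra of a complex simple Lie algebra $\fg$, containing a principal $\mathfrak{sl}_2$. Then $\fh$ is this $\mathfrak{sl}_2$, or $(\fg,\fh)$ is of type
\[(A_{2n-1},C_n),\ (A_{2n},B_n),\ (D_n,B_{n-1}),\ (E_6,F_4),\ (A_6,G_2),\ (B_3,G_2)\ \text{or}\ (D_4,G_2).\]
In each case $\fh$ is unique up to an automorphism of $\fg$.
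\end{fact}

All automorphisms of the proper subalgebras in this list are inner. Hence the subalgebras of $\fg$ that contain a principal $\mathfrak{sl}_2$ are simple, and any isomorphism between two of them extends to an automorphism of $\fg$.

\subsection{Hitchin representations}

For $\gamma\in\Gamma\smallsetminus\{1\}$, we denote by $\gamma^+,\gamma^-\in\partial\Gamma$ its attracting and repelling fixed points. The following is a consequence of the positivity and the Anosov property of Hitchin representations.

\begin{fact}[{\cite{Lab06,FG06,GW12}}]\label{fact:hitchin}
Let $\rho:\Gamma\to G$ be a Hitchin representation.
\begin{enumerate}
\item For $\gamma\neq1$, the element $\rho(\gamma)$ is conjugate to $\exp\lambda(\rho(\gamma))$. The numbers $\alpha(\lambda(\rho(\gamma)))$, for $\alpha\in\Delta$, are positive, and their ratios are bounded independently of $\gamma$.
\item There is a continuous equivariant map $\xi:\partial\Gamma\to\Fl$ which sends each $\gamma^+$ to the attracting flag of $\rho(\gamma)$, and distinct points to transverse flags.
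\item If the image under $\xi$ of a triple of distinct points is $k\cdot(B^+,n\cdot B^+,B^-)$, with $k\in G$ and $n\in N^-$, then $p_\alpha(n)\neq0$ for all $\alpha$. Likewise, $q_\alpha(n)\neq0$ if it is $k\cdot(B^+,n\cdot B^-,B^-)$ with $n\in N^+$.
\end{enumerate}
\end{fact}

In particular, the image of a non-cyclic subgroup of $\Gamma$ has trivial centraliser, since this centraliser fixes three flags of $\xi(\partial\Gamma)$. A \emph{frame} for $\gamma$ is an element $k_\gamma\in G$ such that $\rho(\gamma)=k_\gamma\exp(\lambda(\rho(\gamma)))k_\gamma^{-1}$. It is unique up to right multiplication by $T$.

The class of Hitchin representations is stable under $\Aut(G)$ and $\Aut(\Gamma)$. Up to conjugation, they all lie in one connected component $\Hit$ of $\mathrm{Hom}(\Gamma,G)$, which is a semi-algebraic analytic manifold. We always conjugate our representations into $\Hit$.

\subsection{Handles}

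Fix a standard presentation of $\Gamma$, with generators $a_i,b_i$ and relation $z_1\cdots z_g=1$, where $z_i=a_ib_ia_i^{-1}b_i^{-1}$. Indices are taken modulo $g$. Cutting $S$ along the curves $a_i$ gives a planar surface with standard generators $a_1,\,b_1a_1^{-1}b_1^{-1},\,a_2,\dots$. Hence $a_ia_{i+1}$ and, if $g\geq3$, $a_ia_{i+1}a_{i+2}$ represent simple closed curves. They are non-separating since they are non-zero in homology.

Set $\Gamma_i=\langle a_i,b_i\rangle$. Let $\Lambda_i\subset\Aut(\Gamma)$ be generated by the two Dehn twists $(a_i,b_i)\mapsto(a_i,b_ia_i)$ and $(a_i,b_i)\mapsto(a_ib_i,b_i)$. They fix $z_i$ and the other generators. Let $\Lambda_S\subset\Aut(\Gamma)$ be a group generated by Dehn twists, containing $\Lambda_1$ and surjecting onto the mapping class group. The orbit $\Lambda_S\cdot a_1$ represents all the oriented non-separating simple closed curves (see \cite{FM12}).

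A \emph{basis of the $i$-th handle} is a pair $(c,u)=(f(a_i),f(b_i)^{-1})$ with $f\in\Lambda_i$. We set
\[\hat c=z_i^{-1}c=u^{-1}cu.\]
The moves $(a,b)\mapsto(a,ba^{1-m})\mapsto(a^mb^{-1},ba^{1-m})$ show that, for every $m\in\Z$, the element
\begin{equation}\label{eq:cm}
c_m=c^mu,\qquad\text{for which}\qquad \hat c_m=z_i^{-1}c_m=u^{-1}\,(cuc^{-1})c^m\,u,
\end{equation}
is again the first member of a basis. Since $\Lambda_i$ acts trivially on $\Gamma_j$ for $j\neq i$, the product of the first members of bases of two, or three, distinct consecutive handles is a non-separating simple closed curve.

Given a Hitchin representation $\rho$ and a frame $k_c$, we write $\bar u=k_c^{-1}\rho(u)k_c$. The points $c^\pm$ and $uc^\pm$ are distinct. By Fact~\ref{fact:hitchin}, we thus have $\bar u\in N^-TN^+$ and
\begin{equation}\label{eq:nonzero}
p_\alpha(\bar u)\,q_\alpha(\bar u)\neq0\qquad\text{for all }\alpha\in\Delta.
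\end{equation}
This product does not depend on the frame.

\subsection{The hyperelliptic involution}

Suppose that $g=2$. Define an automorphism $h_i$ of $\Gamma_i$ by $h_i(a_i)=a_i^{-1}z_i$ and $h_i(b_i)=z_i^{-1}b_i^{-1}$. A direct computation shows that $h_i$ fixes $z_i$, commutes with the two generators of $\Lambda_i$, and satisfies $h_i^2(\gamma)=z_i^{-1}\gamma z_i$. Let $h\in\Aut(\Gamma)$ be equal to $h_1^{-1}$ on $\Gamma_1$ and to $h_2$ on $\Gamma_2$. Then $h^2$ is inner and $h$ acts by $-1$ on homology, so $h$ represents the hyperelliptic involution. For bases $(c,u)$ and $(d,v)$ of the first and second handles, we have
\begin{equation}\label{eq:h}
h(\hat c)=c^{-1}\qquad\text{and}\qquad h(d)=\hat d^{-1}.
\end{equation}
The hyperelliptic involution is central in the mapping class group \cite{FM12}. As it reverses the curve $a_2$, it reverses every non-separating simple closed curve. This proves that (2) implies (1) in Theorem~\ref{thm:jordan}.

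\begin{rem}\label{rem:sharp}
If $G\neq\PGL_2(\R)$, then for $\rho$ in a dense open subset of $\Hit$, the representation $\rho\circ h$ is not of the form $\tau\circ\rho$ with $\tau\in\Aut(G)$. Indeed, each of the finitely many outer classes has a representative $\tau$ that fixes the principal $\PGL_2(\R)$ pointwise. Both $\tau$ and $h$ fix a Fuchsian point of the character variety. By the Eichler--Shimura isomorphism, the tangent space at this point is $\bigoplus_kH^0(S,K^k)\otimes W_k$, where $W_k$ is the multiplicity space of the $(2k-1)$-dimensional $\mathfrak{sl}_2$-module in $\fg$. There $h$ acts on the first factors only and $\tau$ on the second factors only. Now $W_k\neq0$ for some $k\geq3$, and $h$ has two eigenspaces in $H^0(S,K^k)$, of dimensions $k+1$ and $k-2$. So $h$ and $\tau$ act differently, and we conclude by analyticity.
\end{rem}

\section{Twisting along simple curves}\label{sec:twist}

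From now on we fix $\sigma=(\rho_1,\rho_2)\in\Hit^2$. We denote by $\xi_1,\xi_2$ the boundary maps and set $\lambda_i(\gamma)=\lambda(\rho_i(\gamma))$.

\subsection{Orbits are irreducible}

\begin{defi}
Let $\Lambda\subset\Aut(\Gamma)$ be generated by Dehn twists. A function on $\Lambda$ is \emph{tame} if it has the form $f\mapsto P(\sigma\circ f)$, where $P:\Hit^2\to\R$ is analytic and definable in the real exponential field. A property holds for \emph{generic} $f\in\Lambda$ if it holds outside the zero set of a non-zero tame function.
\end{defi}

Linear forms in the Jordan projections $\lambda_i(f(\gamma))$ and polynomials in the flags $\xi_i(f(\gamma)^\pm)$ are tame. Here we view $\Fl$ as an affine real algebraic variety.

\begin{lemma}\label{lem:domain}
The tame functions on $\Lambda$ form an integral domain. In particular, a finite conjunction of generic properties is generic, and a tame function which vanishes generically is zero.
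\end{lemma}

\begin{proof}
A Dehn twist $D$ along $\gamma$ either multiplies the stable letter of an HNN splitting by $\gamma$, or conjugates one factor of an amalgam by $\gamma$. By Fact~\ref{fact:hitchin}, the powers $\rho(\gamma)^t$ make sense for real $t$, and so does $\rho\circ D^t$. This defines an analytic and definable map $\Hit\times\R\to\Hit$.

Let $P_1,P_2$ define tame functions with $P_1(\sigma\circ f_1)\neq0$ and $P_2(\sigma\circ f_2)\neq0$. There are twists $D_1,\dots,D_k\in\Lambda$ such that $f_1$ and $f_2$ both have the form $D_1^{t_1}\cdots D_k^{t_k}$ with $t\in\Z^k$. The two analytic functions $t\mapsto P_j(\sigma\circ D_1^{t_1}\circ\dots\circ D_k^{t_k})$ on $\R^k$ are non-zero, hence so is their product. The real exponential field is o-minimal \cite{Wil96}, so a definable analytic function on $\R$ with infinitely many zeros is zero. By induction on $k$, the product cannot vanish on $\Z^k$.
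\end{proof}

\subsection{An expansion of eigenvalues and fixed flags}

For $s\in\R_{>0}^\Delta$, let $t(s)\in\exp\fa$ be given by $t(s)^\alpha=1/s_\alpha$.

\begin{lemma}\label{lem:expansion}
Let $M\in N^-TN^+$, and write $p_\alpha=p_\alpha(M)$ and $q_\alpha=q_\alpha(M)$. There are analytic maps $\ell,n^-,n^+$ from a neighbourhood of $0\in\R^\Delta$ to $\fa,N^-,N^+$ with the following properties. For small $s\in\R_{>0}^\Delta$, we have $\lambda(t(s)M)=\log t(s)+\ell(s)$, the attracting flag of $t(s)M$ is $n^-(s)\cdot B^+$, and the repelling flag of $Mt(s)$ is $n^+(s)^{-1}\cdot B^-$. Moreover, up to $O(|s|^2)$,
\[\ell(s)=\delta(M)+\sum_\alpha s_\alpha p_\alpha q_\alpha\,\alpha^\vee,\qquad \log n^-(s)=\sum_\alpha s_\alpha p_\alpha F_\alpha,\qquad \log n^+(s)=\sum_\alpha s_\alpha q_\alpha E_\alpha.\]
\end{lemma}

\begin{proof}
Conjugation by $t(s)$ on $N^-$ extends to a polynomial family $(\epsilon_s)_{s\in\R^\Delta}$ of endomorphisms, and $\epsilon_0$ is trivial. By the implicit function theorem, the equation $n=\epsilon_s((Mn)_-)$ has an analytic solution $n=n^-(s)$ near $0$, with the announced first-order term. It satisfies
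\[n^{-1}\,t(s)M\,n=t(s)(Mn)_0(Mn)_+\in B^+.\]
For small positive $s$, it follows that $n\cdot B^+$ is the attracting flag, and that we can take $\ell(s)=\delta(Mn)=\delta(M)+\delta(M_+n)$. In $V_\alpha$ we have $(M_+n)_{11}=1+s_\alpha p_\alpha q_\alpha+O(|s|^2)$, which gives the expansion of $\ell$. The statement on $n^+$ follows by transposition.
\end{proof}

We will read off the coefficients of such expansions as follows. Consider a finite family $(\mu_\alpha)$ of positive numbers. We call one of its values \emph{indecomposable} if it is not a sum of two or more members of the family, repetitions being allowed.

\begin{lemma}\label{lem:dirichlet}
Set $s(m)=(e^{-m\mu_\alpha})_\alpha$. Let $P$ be analytic near $0$, and suppose that $P(s(m))$ is constant for large integers $m$. Then $\sum_{\mu_\alpha=\mu}\partial_\alpha P(0)=0$ for every indecomposable value $\mu$.
\end{lemma}

\begin{proof}
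The Taylor series of $P$ expresses $P(s(m))-P(0)$ as an absolutely convergent series $\sum_\mu C_\mu e^{-m\mu}$, over a discrete set of positive exponents. If some $C_\mu$ were non-zero, the first such term would dominate the others as $m\to\infty$. So all the $C_\mu$ vanish. When $\mu$ is indecomposable, $C_\mu$ is the sum in the statement.
\end{proof}

\section{The span of the simple Jordan spectrum}\label{sec:span}

Denote by $\Delta_2=\Delta\sqcup\Delta$ the set of simple roots of $G\times G$, and set $\lambda_\sigma=(\lambda_1,\lambda_2)$. We say that $c\in\Gamma$ is \emph{non-resonant} if all the values of the family $(\alpha(\lambda_\sigma(c)))_{\alpha\in\Delta_2}$ are indecomposable.

\begin{prop}\label{prop:span}
Let $(\Lambda,a)$ be $(\Lambda_i,a_i)$ or $(\Lambda_S,a_1)$, and let $\ft\subset\fa\oplus\fa$ be the span of $\lambda_\sigma(\Lambda\cdot a)$. Then
\begin{enumerate}
\item\label{it:nonres} $f(a)$ is non-resonant for generic $f\in\Lambda$;
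\item\label{it:sub} there are a subalgebra $\fh\subset\fg\oplus\fg$ and a principal $\mathfrak{sl}_2$-triple $(E,H,F)$ of $\fg\oplus\fg$ contained in $\fh$, such that $\alpha(H)=2$ for all $\alpha\in\Delta_2$ and $\ft$ is the centraliser of $H$ in $\fh$;
\item\label{it:dense} $\lambda_\sigma(\Lambda\cdot a)$ generates a dense subgroup of $\ft$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the linear forms $\alpha-(\beta_1+\dots+\beta_k)$, with $k\geq1$ and $\alpha,\beta_j\in\Delta_2$. By the bound on ratios in Fact~\ref{fact:hitchin}, which also holds between the two factors since both Jordan projections are comparable to the hyperbolic length, only finitely many of these forms vanish somewhere on $\lambda_\sigma(\Lambda\cdot a)$. By Lemma~\ref{lem:domain}, for generic $c=f(a)$, each of these forms that vanishes at $\lambda_\sigma(c)$ vanishes on $\ft$. Fix such a $c$.

Let $\mu_1,\dots,\mu_r$ be the indecomposable values of $(\alpha(\lambda_\sigma(c)))_\alpha$, and let $I_j\subset\Delta_2$ be the set of roots that take the value $\mu_j$. The roots of $I_j$ agree on $\ft$, and the restriction to $\ft$ of any simple root is a sum of roots of $I_1\cup\dots\cup I_r$. Hence $\dim\ft\leq r$.

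Complete $c$ to the image $(c,u)$ of the standard basis under $f$. By \eqref{eq:cm}, the vector $\lambda_\sigma(c^mu)-m\lambda_\sigma(c)$ lies in $\ft$ for all $m$. Let $\psi$ be a linear form which takes integer values on $\lambda_\sigma(\Lambda\cdot a)$. By Lemma~\ref{lem:expansion}, applied to $\bar u$ in both factors, the sequence $\psi(\lambda_\sigma(c^mu)-m\lambda_\sigma(c))$ converges, so it is eventually constant. By Lemma~\ref{lem:dirichlet}, $\psi$ vanishes on the vectors
\[H_j=\sum_{\alpha\in I_j}\kappa_\alpha\,\alpha^\vee,\qquad\text{where }\kappa_\alpha=p_\alpha(\bar u)q_\alpha(\bar u).\]
This applies to every form that vanishes on $\ft$, so $H_j\in\ft$. By \eqref{eq:nonzero} the $H_j$ are linearly independent, hence they form a basis of $\ft$. Thus every $\psi$ as above vanishes on $\ft$, which proves \eqref{it:dense}.

The vector $\lambda_\sigma(c)$ lies in the open Weyl chamber, so all its coordinates in the basis of simple coroots are positive. As it is a combination of the $H_j$, the sets $I_j$ cover $\Delta_2$. This proves \eqref{it:nonres}. By a dimension count, $\ft$ is the set of all vectors on which the roots of each $I_j$ agree.

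Set $E_j=\sum_{\alpha\in I_j}E_\alpha$ and $F_j=\sum_{\alpha\in I_j}\kappa_\alpha F_\alpha$. These are eigenvectors of $\ft$, and they satisfy $[E_j,F_j]=H_j$ and $[E_j,F_k]=0$ for $j\neq k$. Therefore the algebra $\fh$ that they generate is the direct sum of $\ft$, of the algebra generated by the $E_j$, and of the algebra generated by the $F_j$. The vector $H$ on which all simple roots equal $2$ belongs to $\ft$, and its centraliser in $\fh$ is $\ft$. Write $H=\sum_j k_jH_j$. Then $(\sum_jE_j,H,\sum_jk_jF_j)$ is a principal triple, which proves \eqref{it:sub}.
\end{proof}

\section{Cross-ratios between two handles}\label{sec:handles}

In this section we fix two distinct handles $i,j$. The pairs $(c,u)$ and $(d,v)$ range over their respective bases, and we regard functions of these two bases as functions on $\Lambda_i\times\Lambda_j$. Such a function is \emph{separable} if it is the sum of a function of $(c,u)$ and a function of $(d,v)$.

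\subsection{The mixed derivative}

Given $\rho\in\Hit$, choose a frame for every element of $\Gamma$, and set
\[M=k_c^{-1}\rho(u)k_d,\qquad M'=k_d^{-1}\rho(v)k_c,\qquad L=\delta(M),\qquad L'=\delta(M').\]
We have $\xi(\hat c^-)=\rho(u)^{-1}k_c\cdot B^-$ and $\xi(d^+)=k_d\cdot B^+$. These flags are transverse, so $M\in N^-TN^+$. The double differences of $L$ are the cross-ratios between flags $\xi(\hat c^-)$ and flags $\xi(d^+)$. Similarly, those of $L'$ are the cross-ratios between flags $\xi(\hat d^-)$ and flags $\xi(c^+)$. For $\alpha\in\Delta$, set
\begin{equation}\label{eq:R}
R_\alpha=\frac{e^{\alpha(\lambda(\rho(c)))}\,q_\alpha(\bar u)\,p_\alpha(\bar v)}{M_0^\alpha},\qquad
R'_\alpha=\frac{e^{\alpha(\lambda(\rho(d)))}\,q_\alpha(\bar v)\,p_\alpha(\bar u)}{(M'_0)^\alpha}.
\end{equation}
These numbers are non-zero and independent of the frames, and they are analytic and definable functions of $\rho$. We write $R=\sum_\alpha R_\alpha\alpha^\vee$ and $R'=\sum_\alpha R'_\alpha\alpha^\vee$. We add an index $1$ or $2$ when $\rho$ is $\rho_1$ or $\rho_2$.

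\begin{lemma}\label{lem:mixed}
Let $\psi$ be a linear form on $\fa^4$. If $\psi(L_1,L_1',L_2,L_2')$ is separable, then $\psi(R_1,R_1',R_2,R_2')=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:domain} and Proposition~\ref{prop:span}, we may assume that $c$ and $d$ are non-resonant. Consider bases with first members $c_m=c^mu$ and $d_n=d^nv$. Set $s(m)=(e^{-m\alpha(\lambda_\sigma(c))})_{\alpha\in\Delta_2}$ and $s'(n)=(e^{-n\alpha(\lambda_\sigma(d))})_{\alpha\in\Delta_2}$. By \eqref{eq:cm} and Lemma~\ref{lem:expansion}, for each of the two representations and for large $m,n$,
\begin{equation}\label{eq:approach}
\xi(\hat c_m^-)=\rho(u)^{-1}k_c\,n^+(s(m))^{-1}\cdot B^-,\qquad \xi(d_n^+)=k_d\,n^-(s'(n))\cdot B^+.
\end{equation}
Here $n^-$ is associated to $\bar v$. The map $n^+$ is associated to $k_c^{-1}\rho(cuc^{-1})k_c$, whose coefficient $q_\alpha$ is $e^{\alpha(\lambda(\rho(c)))}q_\alpha(\bar u)$. Up to separable terms, the value of $L$ at $(c_m,d_n)$ is thus the value at $(s(m),s'(n))$ of the analytic function
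\[(s,s')\longmapsto\delta\big(n^+(s)\,M\,n^-(s')\big).\]
Let $\partial$ and $\partial'$ denote the derivatives in $s$ and $s'$ in the direction $(1,\dots,1)$. In $V_\alpha$, the highest weight vector is killed by $F_\beta$ for $\beta\neq\alpha$, and dually. Hence, by \eqref{eq:block}, the derivative $\partial\partial'$ of this function at the origin is $R$. In the same way, $L'$ gives $R'$.

We have obtained an analytic function $P(s,s')$ such that $\partial\partial'P(0,0)=\psi(R_1,R_1',R_2,R_2')$ and $P(s(m),s'(n))$ is a function of $m$ plus a function of $n$. For large fixed $n$, the sequence $P(s(m),s'(n))-P(s(m),0)$ is then eventually constant. Lemma~\ref{lem:dirichlet} and non-resonance give $\partial P(0,s'(n))=\partial P(0,0)$. A second application of the same lemma gives $\partial\partial'P(0,0)=0$.
\end{proof}

\subsection{Horizontal curves}

The lines $\R F_\alpha\subset\fg/\mathfrak b^+$ are $B^+$-invariant, so they define $G$-invariant line fields on $\Fl$. We call a tangent vector \emph{horizontal} if it lies in their sum, and \emph{regular} if, in addition, all its components are non-zero. A \emph{regular curve} is a germ of analytic curve $(\R,0)\to\Fl$ with regular tangent vectors.

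\begin{lemma}\label{lem:curves}
\begin{enumerate}
\item\label{it:free} An element of $G$ that fixes a regular curve pointwise is trivial.
\item\label{it:unique} Let $x_1,y_1,x_2,y_2$ be regular curves, with $x_k(0)$ transverse to $y_k(0)$. Suppose that the cross-ratio $[y_k(t),y_k(0);x_k(s),x_k(0)]$ does not depend on $k\in\{1,2\}$. Then there is $D\in G$ such that $D\cdot x_1=x_2$ and $D\cdot y_1=y_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
A regular curve through $B^+$ has the form $x(s)=n(s)\cdot B^+$, where $n(s)\in N^-$, $n(0)=1$ and $n^{-1}\dot n=\sum_\alpha A_\alpha(s)F_\alpha$ with $A_\alpha(0)\neq0$.
\begin{enumerate}
\item An element that fixes $x(0)$ and $\dot x(0)$ lies in $N^+$, which acts freely on the flags transverse to $B^+$. Conjugate $n(s)$ by the element of $T$ on which all simple roots equal $s$. As $s\to0$, the result tends to $\exp(\sum_\alpha A_\alpha(0)F_\alpha)$. This element lies in a principal $\PGL_2(\R)$ and sends $B^+$ to a flag transverse to $B^+$. So $x(s)$ is transverse to $B^+$ for small $s\neq0$.

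\item We may assume that $x_k(0)=B^+$ and $y_k(0)=B^-$. Write $x_k=n_k\cdot B^+$ as above, with coefficients $A_{k,\alpha}$. Write $y_k=m_k^{-1}\cdot B^-$, with $m_k(t)\in N^+$ and $\dot m_km_k^{-1}=\sum_\alpha C_{k,\alpha}(t)E_\alpha$. The cross-ratio is $\delta(m_k(t)n_k(s))$. The mixed derivative of its image under $\omega_\alpha$ is $A_{k,\alpha}(s)C_{k,\alpha}(0)$ at $(s,0)$, and $A_{k,\alpha}(0)C_{k,\alpha}(t)$ at $(0,t)$. Acting by $T$, we arrange that $A_{1,\alpha}(0)=A_{2,\alpha}(0)$ for all $\alpha$. Then $C_{1,\alpha}=C_{2,\alpha}$ and $A_{1,\alpha}=A_{2,\alpha}$, whence $m_1=m_2$ and $n_1=n_2$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Cross-ratios determine the representation on two handles}

\begin{prop}\label{prop:conj}
Suppose that $\lambda_1=\lambda_2$ on non-separating simple closed curves, and that $L_1-L_2$ is separable. Then the restrictions of $\rho_1$ and $\rho_2$ to $\langle\Gamma_i,\Gamma_j\rangle$ are conjugate.
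\end{prop}

\begin{proof}
Set $\xi_\sigma=(\xi_1,\xi_2)$. Let $X\subset\Fl^2$ be the Zariski closure of the set of points $\xi_\sigma(d^+)$, and $Y\subset\Fl^2$ that of the set of points $\xi_\sigma(\hat c^-)$. Both are irreducible by Lemma~\ref{lem:domain}. Since $L_1-L_2$ is separable, the cross-ratios between these two sets of points are the same in both factors of $\Fl^2$. The functions $\exp(2\omega_\alpha[\,\cdot\,,\cdot\,;\cdot\,,\cdot\,])$ are rational, so this remains true on $Y^2\times X^2$, wherever the cross-ratios are defined.

Let $X_0$ be the non-empty Zariski-open set of non-singular points of $X$ at which the space of tangent vectors to $X$ that are horizontal in both factors has minimal dimension. These spaces form an analytic distribution on the manifold $X_0$. For generic $(d,v)$, the element $d$ is non-resonant and $\xi_\sigma(d^+)\in X_0$. Fix such a basis. Any polynomial that vanishes on $X$ vanishes at the points $\xi_\sigma(d_n^+)$ of \eqref{eq:approach}. By Lemma~\ref{lem:dirichlet}, its differential kills the vector given in each factor by
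\[k_d\cdot\sum_\alpha p_\alpha(\bar v)F_\alpha.\]
This vector is therefore tangent to $X$, and it is regular in both factors by \eqref{eq:nonzero}. Extend it to a local analytic section of the distribution and integrate. We obtain a pair of regular curves $(x_1,x_2)$ contained in $X$ and starting at $\xi_\sigma(d^+)$.

In the same way, for generic $(c,u)$, there is a pair of regular curves $(y_1,y_2)$ contained in $Y$ and starting at $\xi_\sigma(\hat c^-)$. Choose one such pair for each generic basis of either handle. Lemma~\ref{lem:curves}.\ref{it:unique} gives $D\in G$ with $D\cdot x_1=x_2$ and $D\cdot y_1=y_2$. By Lemma~\ref{lem:curves}.\ref{it:free}, each of these two equations determines $D$. The first shows that $D$ does not depend on $(c,u)$, and the second that it does not depend on $(d,v)$. Thus
\[D\cdot\xi_1(d^+)=\xi_2(d^+)\qquad\text{and}\qquad D\cdot\xi_1(\hat c^-)=\xi_2(\hat c^-)\]
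for generic bases, hence for all bases by Lemma~\ref{lem:domain}.

As $m\to-\infty$, we have $d_m^+\to d^-$ and $\hat c_m^-\to\hat c^+$ in $\partial\Gamma$, by \eqref{eq:cm}. So $D\cdot\xi_1$ and $\xi_2$ also agree at $d^-$ and at $\hat c^+$. Each element $\rho_k(\gamma)$ is determined by its two fixed flags $\xi_k(\gamma^\pm)$ and its Jordan projection. Therefore $D\rho_1D^{-1}$ and $\rho_2$ agree on all the elements $d$ and $\hat c$. These include $a_j$, $a_jb_j$, $b_ia_ib_i^{-1}$ and $b_ia_i$, which generate $\langle\Gamma_i,\Gamma_j\rangle$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

In Sections~\ref{sec:three} and~\ref{sec:two} we assume that $\lambda_1=\lambda_2$ on non-separating simple closed curves. We will use the following observation. Let $H_1,\dots,H_k$ lie in the open Weyl chamber and let $K_1,\dots,K_k\in N^-TN^+$. When all the $m_j$ tend to infinity,
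\begin{equation}\label{eq:limit}
\lambda\big(e^{m_1H_1}K_1\cdots e^{m_kH_k}K_k\big)-\sum_jm_jH_j\longrightarrow\sum_j\delta(K_j).
\end{equation}
Indeed, in $V_\alpha$, the matrix $e^{-m\omega_\alpha(H_j)}e^{mH_j}$ tends to the projector onto the highest weight line.

\subsection{Proof of Theorem~\ref{thm:jordan} in genus at least three}\label{sec:three}

Let $(c,u)$ and $(d,v)$ be bases of the handles $i$ and $i+1$, and fix a basis $(a,w)$ of the handle $i+2$. The curves $c^mu\,d^nv\,a^rw$ are simple and non-separating. By \eqref{eq:limit}, the vector
\[L+\delta\big(k_d^{-1}\rho(v)k_a\big)+\delta\big(k_a^{-1}\rho(w)k_c\big)\]
is the same for $\rho_1$ and $\rho_2$. The last two terms are separable, hence so is $L_1-L_2$. By Proposition~\ref{prop:conj}, some $D_i\in G$ conjugates $\rho_1$ to $\rho_2$ on $\langle\Gamma_i,\Gamma_{i+1}\rangle$. The centraliser of $\rho_1(\Gamma_{i+1})$ is trivial, so $D_i=D_{i+1}$ for all $i$. Thus $\rho_1$ and $\rho_2$ are conjugate.\qed

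\subsection{Proof of Theorem~\ref{thm:jordan} in genus two}\label{sec:two}

Let $(c,u)$ and $(d,v)$ range over the bases of the first and second handles.

\begin{lemma}\label{lem:alternative}
For each $\alpha\in\Delta$, either $R_{1,\alpha}=R_{2,\alpha}$ identically, or $R_{1,\alpha}=R'_{2,\alpha}$ identically.
\end{lemma}

\begin{proof}
Applying \eqref{eq:limit} to the simple curves $c^mu\,d^nv$ gives $L_1+L_1'=L_2+L_2'$. By Lemma~\ref{lem:mixed},
\[R_{1,\alpha}+R'_{1,\alpha}=R_{2,\alpha}+R'_{2,\alpha}.\]
Next we compare the products. By \eqref{eq:R},
\[|R_\alpha R'_\alpha|=e^{\alpha(\lambda(\rho(c))+\lambda(\rho(d))-L-L')}\,|p_\alpha(\bar u)q_\alpha(\bar u)|\,|p_\alpha(\bar v)q_\alpha(\bar v)|.\]
The exponential factor is the same for both representations. When $c$ is non-resonant, we apply Lemmas~\ref{lem:expansion} and~\ref{lem:dirichlet} to the identity $\omega_\alpha(\lambda_1(c^mu)-\lambda_2(c^mu))=0$. This shows that $p_\alpha(\bar u)q_\alpha(\bar u)$ is the same for both representations. By Lemma~\ref{lem:domain} this holds for every basis, and likewise for $\bar v$. Finally, $R_\alpha R'_\alpha$ does not vanish on the connected space $\Hit$, so its sign is constant there. Hence
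\[R_{1,\alpha}R'_{1,\alpha}=R_{2,\alpha}R'_{2,\alpha}.\]
The two identities imply that $(R_{1,\alpha}-R_{2,\alpha})(R_{1,\alpha}-R'_{2,\alpha})=0$, and we conclude by Lemma~\ref{lem:domain}.
\end{proof}

\begin{lemma}\label{lem:consistent}
At least one of the functions $L_1-L_2$ and $L_1-L_2'$ is separable.
\end{lemma}

\begin{proof}
Let $J$ be the set of $\alpha\in\Delta$ for which $R_{1,\alpha}-R_{2,\alpha}$ is not identically zero, and $J'$ the analogous set for $R_{1,\alpha}-R'_{2,\alpha}$. They are disjoint by Lemma~\ref{lem:alternative}.

By \eqref{eq:R}, the functions $\log|R_\alpha|+\alpha(L)$ and $\log|R'_\alpha|+\alpha(L')$ are separable. So $\alpha(L_1-L_2)$ is separable for $\alpha\notin J$, and $\alpha(L_1-L'_2)$ is separable for $\alpha\notin J'$. It is therefore enough to show that $J$ or $J'$ is empty.

For $\alpha\notin J$, Lemma~\ref{lem:mixed} gives
\[0=\alpha(R_1-R_2)=\sum_{\beta\in J}\alpha(\beta^\vee)\,(R_{1,\beta}-R_{2,\beta}).\]
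Thus no vertex of the Dynkin diagram outside $J$ has exactly one neighbour in $J$. The same holds for $J'$.

If an end of the diagram lies outside $J$, then by induction so does the whole branch that starts at this end, including the triple vertex if there is one. If two branches lie outside $J$, the same induction continues along the third. Hence a non-empty $J$ contains all the ends of a linear diagram, and at least two of the three ends of a diagram of type $D$ or $E$. The same is true of $J'$. Being disjoint, $J$ and $J'$ cannot both be non-empty.
\end{proof}

If $L_1-L_2$ is separable, then $\rho_1$ and $\rho_2$ are conjugate by Proposition~\ref{prop:conj}. Otherwise $L_1-L_2'$ is separable, and we consider $\rho_3=\rho_2^*\circ h$. It has the same Jordan projections as $\rho_2$ on non-separating simple closed curves. By \eqref{eq:h}, its boundary map satisfies
\[\xi_3(\hat c^-)=\theta\,\xi_2(c^+)\qquad\text{and}\qquad\xi_3(d^+)=\theta\,\xi_2(\hat d^-).\]
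By \eqref{eq:dual}, the function $L_3$ associated to $\rho_3$ has the same double differences as $L_2'$. So $L_1-L_3$ is separable, and $\rho_1$ is conjugate to $\rho_3$ by Proposition~\ref{prop:conj}. Since $h^2$ is inner, $\rho_2$ is conjugate to $\rho_1^*\circ h$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:last}

Apply Proposition~\ref{prop:span} to $\Lambda_S$. The form $(H_1,H_2)\mapsto\varphi_1(H_1)-\varphi_2(H_2)$ vanishes on $\ft$. The two projections $\fh_1,\fh_2\subset\fg$ of $\fh$ contain a principal $\mathfrak{sl}_2$, so they are simple by Fact~\ref{fact:dynkin}. By Goursat's lemma, $\fh$ is either $\fh_1\oplus\fh_2$ or the graph of an isomorphism $\fh_1\to\fh_2$.

In the first case, $\ft$ is the sum of its two projections. Then $\varphi_1\circ\lambda_1$ vanishes on all non-separating simple closed curves, contrary to our assumption.

In the second case, the isomorphism extends to an automorphism of the complexification of $\fg$, by Fact~\ref{fact:dynkin}. Since $H\in\fh$, this automorphism fixes the vector of $\fa$ on which all simple roots equal $2$. It therefore acts on $\fa$ as a symmetry $\nu$ of the Dynkin diagram, and $\lambda_2=\nu\circ\lambda_1$ on non-separating simple closed curves. As $G$ is split, $\nu$ is induced by some $\tau\in\Aut(G)$ that preserves $T$ and $B^+$. We conclude by applying Theorem~\ref{thm:jordan} to $\tau\circ\rho_1$ and $\rho_2$.\qed

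\subsection{Proofs of the corollaries}

Let $G=\PGL_d(\R)$. For $d=2$ the spectral radius and the Hilbert length each determine the Jordan projection, and Theorem~\ref{thm:jordan} applies directly. Assume that $d\geq3$. The only non-trivial symmetry of the diagram is then the opposition involution $\iota$, and $\lambda(\rho^*(\gamma))=\iota\lambda(\rho(\gamma))$.

Let $\ft_\rho\subset\fa$ be the span of the Jordan projections, under $\rho$, of the non-separating simple closed curves. By Proposition~\ref{prop:span} applied to $(\rho,\rho)$, it is a Cartan subspace of a subalgebra containing a principal $\mathfrak{sl}_2$. The Weyl group of each proper subalgebra in Fact~\ref{fact:dynkin} contains $-1$. Hence
\begin{equation}\label{eq:dichotomy}
\ft_\rho=\fa,\quad\text{or }\iota\text{ fixes }\ft_\rho\text{ pointwise}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:classical}]
The listed representations have the required lengths, by Theorem~\ref{thm:jordan} and the $\iota$-invariance of the Hilbert length. For the Hilbert length, the converse is Theorem~\ref{thm:main}. Suppose that $\rho_2$ has the same spectral radii as $\rho_1=\rho$. By Section~\ref{sec:last}, we have $\lambda_2=\lambda_1$ or $\lambda_2=\iota\lambda_1$ on non-separating simple closed curves. In the second case, the first and last fundamental weights agree on $\ft_\rho$, so $\lambda_2=\lambda_1$ again by \eqref{eq:dichotomy}. We conclude by Theorem~\ref{thm:jordan}.
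\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
By Proposition~\ref{prop:span}.\ref{it:dense}, the group in question is dense in $\ft_\rho$. If $\ft_\rho\neq\fa$, then by \eqref{eq:dichotomy} we may apply Theorem~\ref{thm:jordan} to $\rho$ and $\rho^*$. So $\rho^*$ is conjugate to $\rho$, or $g=2$ and $\rho^*$ is conjugate to $\rho^*\circ h$.
\end{proof}

\end{document}
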